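# On the local intertwining relation for the Arthur packets of quasi-split real groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local intertwining relation for the Arthur packets of Adams, Barbasch and Vogan, for every quasi-split connected reductive group over $\mathbb R$ and every Arthur parameter. When the parameter factors through a Levi subgroup, the normalized intertwining operators act on the induced packet as the component group of the parameter does. The statement requires an extension of the packet to the normalizer of the Levi subgroup, which we construct canonically from a Whittaker datum. The proof is local and uses no classification of groups.

## 1. Introduction

This article determines how normalized intertwining operators act on the representations induced from an Arthur packet of a quasi-split real group.

Let $G$ be a quasi-split connected reductive group over $\mathbb R$ with a fixed Whittaker datum, and let $\psi:W_{\mathbb R}\times \mathrm{SL}_2(\mathbb C)\to{}^LG$ be an Arthur parameter. Write $S_\psi$ for its centralizer in $\widehat G$ and $A(\psi)=S_\psi/S_\psi^0$. As in Mœglin–Renard [MR], we regard the packet of $\psi$ as a representation of $G(\mathbb R)\times A(\psi)$,
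$$\pi^A(\psi,G)=\bigoplus_{\pi\in\Pi(\psi,G)}\pi\boxtimes\rho_\pi .$$
Adams, Barbasch and Vogan defined the $\rho_\pi$ by microlocal geometry and proved endoscopic character identities for them [ABV]. The unitarity of the $\pi$ was proved recently [AIMV].

Arthur's local conjectures contain a further assertion ([A1, §7]; see also [A2]). Suppose that $\psi$ factors through ${}^LM$, where $P=MU$ is a parabolic subgroup. Then $\pi^A(\psi,G)$ is induced from $\pi^A(\psi,M)$. If the component groups for $M$ and $G$ agree, this describes it completely; such is the reduction to good parity in [MR, §5]. In general the group for $G$ is larger, and its additional elements should act by intertwining operators. This is the *local intertwining relation*. It is the identity which converts the traces of intertwining operators in the trace formula into endoscopic terms.

For tempered parameters the question goes back to Shelstad [She] and Shahidi [Sha]. For non-tempered parameters, the relation was proved for quasi-split symplectic, orthogonal and unitary groups by Arthur [A3] and Mok [Mok], with the complements of [AGIKMS]. These proofs are global and use the stabilized twisted trace formula. Inner forms of $\mathrm{GL}_N$ are treated in [AKMS]. We know of no general result for other groups, in particular for the exceptional ones. The tempered method does not extend, since intertwining operators need not span the commuting algebra of a non-tempered induced representation [BJ].

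Let $\widehat A_M$ be the identity component of $Z(\widehat M)^\Gamma$, and let $N_\psi$ be its normalizer in $S_\psi$. An element $u\in N_\psi$ determines an element $w_u$ of $N_G(M)/M$. Arthur's normalized operator $R_P(w_u,\tau,\psi)$ maps $I_P(\tau)$ to $I_P(w_u\tau)$. To obtain an endomorphism one must identify $w_u\pi^A(\psi,M)$ with $\pi^A(\psi,M)$, and our first result does so (Theorem 5.2 in the text).

**Theorem 1.1.** *The representation $\pi^A(\psi,M)$ has a canonical model, on which every $u\in N_\psi$ defines an isomorphism $\pi^A(u):w_u\pi^A(\psi,M)\to\pi^A(\psi,M)$. These isomorphisms are multiplicative in $u$ and extend the action of $S_\psi\cap\widehat M$. They are Whittaker normalized on the member of the Langlands packet of $\phi_\psi$ whose standard module is generic.*

The main result is the following (Theorem 6.2 in the text).

**Theorem 1.2.** *There is an isomorphism of representations of $G(\mathbb R)$*
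$$I_P\big(\pi^A(\psi,M)\big)\simeq\pi^A(\psi,G)$$
*which, for every $u\in N_\psi$, carries*
$$R(u)=I_P(\pi^A(u))\circ R_P\big(w_u,\pi^A(\psi,M),\psi\big)$$
*to the action of the image of $u$ in $A(\psi)$.*

**Corollary 1.3.** *Let $u\in N_\psi$.*

1. *For every test function $f$ on $G(\mathbb R)$,*
$$\operatorname{tr}\big(R(u)\,I_P(\pi^A(\psi,M))(f)\big)=\sum_{\pi\in\Pi(\psi,G)}\operatorname{tr}\rho_\pi(u)\,\operatorname{tr}\pi(f).$$
2. *If $u\in S_\psi^0$, then every $\tau\in\Pi(\psi,M)$ is fixed by $w_u$, and the normalized operator attached to $w_u$ is scalar on $I_P(\tau)$.*
3. *If $\psi$ factors through no proper Levi subgroup of $M$, the operators $R(u)$ give the whole action of $A(\psi)$.*

Let us be precise about the scope of these statements. Arthur's formulation takes as given an extension of the packet of $M$ to a disconnected group, to be supplied by twisted endoscopy. We use the extension of Theorem 1.1. For general linear factors it is the Whittaker normalized extension of [A3]. For general $M$ we do not compare it with the Kottwitz–Shelstad transfer factors (for discrete parameters, twisted character identities are proved in [KM]). Assertion 2 of the corollary does not involve this choice.

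The proof has three stages. In Section 3 we identify projective representations with semisimple complexes on the space of parameters, in such a way that Whittaker coinvariants become global cohomology. In Section 4 we show that parabolic induction is adjoint to hyperbolic localization. In Sections 5 and 6 we deduce that the geometric action of $u$ is the intertwining operator which preserves Jacquet integrals. Arthur's operator differs from it by a ratio of $L$-values at $s=1$. The poles of these $L$-values are the weights of a transversal slice, and they cancel exactly the Euler class produced by the geometry.

The equivalence of Section 3 is a case of Soergel's conjecture [So]. For regular integral infinitesimal character it is a theorem of Bezrukavnikov and Vilonen [BV], proved again by Ionov and Yun [IY]. We need it for all infinitesimal characters and with a rigid normalization, so we give a proof. It follows the method of Soergel and [BV], and uses an argument of Ginzburg [Gi]. Hyperbolic localization is due to Braden [Br], and its commutation with nearby cycles is treated by Richarz [Ri]. The idea of obtaining intertwiners by comparing attracting sets is familiar from [MO].

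## 2. Notation and known results

Fix a pinning $(B=TN,T,\{X_\alpha\})$ of $G$ over $\mathbb R$. Together with the character $x\mapsto e^{2\pi ix}$, it defines a generic character $\eta$ of $N(\mathbb R)$. Parabolic subgroups $P=MU$ are standard, $M$ carries the induced pinning, and $I_P$ is normalized induction.

Put $\Gamma=\{1,\sigma\}$ and ${}^LG=\widehat G\rtimes\Gamma$, and let $W$ be the absolute Weyl group. We identify $\operatorname{Lie}\widehat T$ with $\mathfrak t^*$. The space $\mathfrak a_M^*=\operatorname{Lie}\widehat A_M$ parametrizes the unramified twists $\tau_\nu$ and $\phi_\nu$ of representations and parameters of $M$. Let $R_M$ be the ring of formal functions on $\mathfrak a_M^*$ at $0$. For $M=T$ we write $\widehat A,\mathfrak a^*,R$. No root of $\widehat G$ vanishes on $\mathfrak a^*$.

Equivariant cohomology has complex coefficients and is completed with respect to the degree, so that $R_M=H^*(B\widehat A_M)$. For equivariant complexes, $\operatorname{Hom}$ means $\prod_n\operatorname{Ext}^n$.

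### 2.1. Geometric parameters

Let $\phi$ be a Langlands parameter. Write $\phi(z)=z^\lambda\bar z^{\lambda'}$ and $y=e^{\pi i\lambda}\phi(j)$. Then $y^2=e^{2\pi i\lambda}$ and $\lambda'=\operatorname{Ad}(y)\lambda$. Let $H$ be the connected centralizer of $y^2$ in $\widehat G$, and $K$ the centralizer of $y$ in $H$. Let $Q\subset H$ be the parabolic subgroup defined by the nonnegative eigenvalues of $\operatorname{ad}\lambda$. Put
$$X=H/Q,\qquad \mathcal X=\widehat G\times_KX .$$
Then $\mathcal X$ is a connected component of the parameter space of [ABV, Ch. 6], with base point $x_\phi$. We call it a *component*. We identify $\widehat G$-equivariant complexes on $\mathcal X$ with $K$-equivariant complexes on $X$, and put $\mathbb H(\mathcal F)=H^*_K(X,\mathcal F)$.

View $\lambda$ as a dominant element of the abstract Cartan algebra of $H$. Let $S$ be the ring of formal functions on that algebra, and $S^\lambda$ the invariants of the stabilizer of $\lambda$. We identify $S^\lambda$ with the completion of $Z(\mathfrak g)$ at $\lambda$. The ring
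$$C=\mathbb H(\mathbb C)=H^*(BK)\otimes_{H^*(BH)}S^\lambda$$
is local, and free over $H^*(BK)$.

A regular dominant $\lambda^+\in\lambda+X^*(T)$ gives a component $\mathcal X^+$ with the same $H$ and $K$, and a projection $p:\mathcal X^+\to\mathcal X$. On a regular component, each simple reflection $s$ of $H$ gives a $\mathbb P^1$-fibration $p_s$ and a functor $\theta_s=p_s^*p_{s*}$. By Leray–Hirsch,
$$\mathbb H(p^*\mathcal F)=S\otimes_{S^\lambda}\mathbb H(\mathcal F),\qquad \mathbb H(\theta_s\mathcal F)=S\otimes_{S^s}\mathbb H(\mathcal F).\tag{2.1}$$

A character $\chi$ of $T(\mathbb R)$ has a parameter $\phi_\chi$, hence a point $x_\chi$. Multiplying $\chi$ by an algebraic character does not change $y$, up to $\widehat T$-conjugacy.

In any component we may take $y\in\widehat T\sigma$. Then $\widehat A$ is a maximal torus of $K$, and its fixed points in $X$ are the points $x_\chi$ lying in $X$. Restriction to $x_\chi$ makes $R$ a $C$-algebra, denoted $R_\chi$. The localization theorem gives
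$$C\otimes_{H^*(BK)}\operatorname{Frac}H^*(BK)=\prod_\chi(\operatorname{Frac}R)^{\operatorname{Stab}_{W^\Gamma}(\chi)},\tag{2.2}$$
where $\chi$ runs over the $W^\Gamma$-classes of characters with $x_\chi\in\mathcal X$.

Call $\chi$ *dominant* if its differential is strictly positive on every positive coroot on which it is an integer. Then the orbit $O_\chi$ of $x_\chi$ is closed, and the stabilizer is the product of $\widehat T^\Gamma$ and a unipotent group.

### 2.2. The packets of Adams, Barbasch and Vogan

In [ABV], an irreducible representation $\pi$ of $G(\mathbb R)$ corresponds to an orbit and an equivariant local system on it, hence to a simple perverse sheaf $\mathrm{IC}(\pi)$. We normalize this so that $\eta$-generic relative discrete series correspond to constant sheaves.

There is a pairing between the Grothendieck groups of representations and of equivariant complexes. A standard representation is paired with $\mathcal F$ by taking the multiplicity of its local system in $\sum(-1)^n\mathcal H^n\mathcal F$. By [ABV, Theorem 1.24], $\langle\pi,\mathrm{IC}(\pi')\rangle=\pm\delta_{\pi,\pi'}$, and $\pi$ is orthogonal to all other simple perverse sheaves.

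For the functors $\mathcal T,\theta_s$ of §2.3, and the map $i$ from parameters of $M$ to parameters of $G$, one has [ABV, Chs. 16, 17, 26]
$$\langle\mathcal T\pi,\mathcal F\rangle=\langle\pi,p^*\mathcal F\rangle,\quad \langle\theta_s\pi,\mathcal F\rangle=\langle\pi,\theta_s\mathcal F\rangle,\quad \langle I_P\tau,\mathcal F\rangle=\langle\tau,i^*\mathcal F\rangle.\tag{2.3}$$
We use the last formula only at regular infinitesimal character.

Given $\phi$, let $\widehat{\mathfrak g}_{a,b}$ be the joint eigenspaces of $(\lambda,\lambda')$, and put
$$\Sigma=\Big\{z\in\bigoplus_{a,b\in\mathbb Z_{<0}}\widehat{\mathfrak g}_{a,b}\ :\ \operatorname{Ad}(y)z=-z\Big\}.$$
The map $z\mapsto\exp(z)x_\phi$ embeds $\Sigma$ in $X$ as a slice transversal to the orbit of $x_\phi$.

Now let $\phi=\phi_\psi$. The image under $\psi$ of the standard nilpotent element of $\mathfrak{sl}_2$ lies in $\widehat{\mathfrak g}_{1,1}$. Through the Killing form it defines a linear form $\xi$ on $\Sigma$, which is a nondegenerate conormal vector [ABV, Prop. 22.9]. Put
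$$\mu_\psi(\mathcal F)=H^*(\Sigma,\xi^{-1}(1);\mathcal F).$$
The diagonal torus of $\mathrm{SL}_2$ contracts $\Sigma$ and rescales $\xi$. Hence $0$ is the only stratified critical point of $\xi$, and $\mu_\psi(\mathcal F)$ is the stalk of vanishing cycles there. For perverse $\mathcal F$ it lies in one degree, independent of $\mathcal F$. The group $S_\psi$ acts on it through $A(\psi)$. By definition [ABV, Ch. 24], $\rho_\pi=\mu_\psi(\mathrm{IC}(\pi))$.

The component groups of real Langlands parameters are elementary abelian $2$-groups. So $\mathrm{IC}(\pi)$ and $\rho_\pi$ are defined over $\mathbb Q$, and $\rho_\pi$ is self-dual.

### 2.3. Whittaker coinvariants and translation functors

We work with finite length representations having a given generalized infinitesimal character, and with their pro-objects. Let $I(\chi)=I_B(\chi)$, and let $\widehat I(\chi)=I_B(\chi\otimes R)$ be its formal unramified deformation.

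Let $V(\pi)$ be the dual of the space of continuous $\eta$-Whittaker functionals on the smooth globalization of $\pi$. Let $D=T_{\rm ad}(\mathbb R)[2]$. Every generic character is conjugate to $\eta$ under $T(\mathbb R)D$. Write $\mathcal T$ for translation from $\lambda^+$ to $\lambda$, $\mathcal T^*$ for its two-sided adjoint, and $\theta_s$ for the self-adjoint wall-crossing functors at regular infinitesimal character. We use the following results.

* **(W1)** $V$ is exact [CHM]. The Jacquet integral gives a natural isomorphism $V(I_P\tau)\simeq V(\tau)$ [Wa, Ch. 15]. In particular $V(\widehat I(\chi))=R$.
* **(W2)** An irreducible representation is *large*, that is, of maximal Gelfand–Kirillov dimension, if and only if one of its $D$-conjugates has $V\ne0$. At regular infinitesimal character, this holds if and only if no $\theta_s$ kills it ([Ko, §6], [V1, Theorem 6.2]).
* **(W3)** There are natural $Z(\mathfrak g)$-linear isomorphisms $V(\mathcal TE)\simeq V(E)$ and $V(\theta_sE)\simeq S\otimes_{S^s}V(E)$.

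Property (W3) is the effect of translation on the Whittaker vectors of an arbitrary $\mathfrak g$-module ([Ko, Theorem 4.6]; see also [Ba]). Indeed, by Kostant's theorem, translation onto or out of a wall acts by a bimodule which is free of rank one over the completed centre on the regular side. So it acts by restriction or extension of scalars.

Translation commutes with induction as follows [V2, Ch. 7]. Let $E'$ be a representation of $M$ whose infinitesimal character $\lambda_1$ is regular for $G$. Let $\alpha$ be the integral root which is simple for the chamber of $\lambda_1$ and corresponds to $s$. Then $\mathcal TI_PE'\simeq I_P\mathcal TE'$. If $\alpha$ is a root of $M$, then $\theta_sI_PE'\simeq I_P\theta_sE'$. If $\alpha$ is a root of $U$, there is a natural exact sequence
$$0\to I_PE'\to\theta_sI_PE'\to I_PE''\to0,\tag{2.4}$$
where $E'\mapsto E''$ is the translation equivalence for $M$ from $\lambda_1$ to $s_\alpha\lambda_1$. In that case $\theta_sI_PE''\simeq\theta_sI_PE'$.

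### 2.4. Normalized intertwining operators

Let $w\in W^\Gamma$ normalize $M$ and preserve its positive roots. Its Langlands–Shelstad representative $\tilde w$ preserves the pinning of $M$. Put $w\tau=\tau\circ\operatorname{Ad}(\tilde w)^{-1}$, so that $V(w\tau)=V(\tau)$. Let
$$J_P(w,\tau_\nu):I_P(\tau_\nu)\to I_P((w\tau)_{w\nu})$$
be the standard operator. It is meromorphic in $\nu$ and functorial in $\tau$. For measures and signs we follow [A3, §2.3] and [AGIKMS, §1].

Put $\widehat{\mathfrak u}_w=\widehat{\mathfrak u}\cap w^{-1}\widehat{\mathfrak u}^-$, and let $\kappa_w$ be the usual product of Langlands constants. Arthur's operator is
$$R_P(w,\tau_\nu,\psi_\nu)=\kappa_w^{-1}\,\varepsilon(0,\phi_{\psi,\nu},\widehat{\mathfrak u}_w)\,\frac{L(1,\phi_{\psi,\nu},\widehat{\mathfrak u}_w)}{L(0,\phi_{\psi,\nu},\widehat{\mathfrak u}_w)}\,J_P(w,\tau_\nu).$$

Put $c(w,\phi)=\kappa_w^{-1}\gamma(0,\phi,\widehat{\mathfrak u}_w)$. We need Shahidi's formula for local coefficients ([Sha, Theorem 3.1]; compare [AGIKMS]) only for principal series of $M$. It says that
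$$c(w,\phi_\chi)\,J_P(w,I^M(\chi))\ \text{ induces the identity of }V(I^M(\chi)).\tag{2.5}$$
This operator is meromorphic in $\chi$. Its poles lie on hyperplanes attached to roots of $U$, so it can be restricted to the family $\chi_\nu$, $\nu\in\mathfrak a_M^*$.

**Lemma 2.1.** *Let $\psi$ be an Arthur parameter of $M$. Put $\ell(\nu)=L(1,\phi_{\psi,\nu},\widehat{\mathfrak u})$, and let $e_\Sigma\in R_M$ be the product of the weights of $\widehat A_M$ on $\Sigma\cap\widehat{\mathfrak u}$.*

*(a) The product $\ell\, e_\Sigma$ is a unit of $R_M$.*

*(b) Suppose that $x_\chi$ and $x_{\phi_\psi}$ lie in the same component for $M$, and that $w=w_u$ with $u\in N_\psi$. Then*
$$R_P(w,\tau_\nu,\psi_\nu)=\frac{\ell(\nu)}{\ell(w\nu)}\,c(w,\phi_{\chi,\nu})\,J_P(w,\tau_\nu).$$

*Proof.* (a) Decompose each weight space of $\widehat A_M$ in $\widehat{\mathfrak u}$ under $W_{\mathbb R}$. A summand induced from $z^a\bar z^b$, with $a-b\in\mathbb Z_{>0}$, has $L$-factor $\Gamma_{\mathbb C}(s+a)$. This has a pole at $s=1$ exactly when $a,b\in\mathbb Z_{<0}$. A summand $\mathrm{sgn}^\epsilon|\cdot|^a$ has $L$-factor $\Gamma_{\mathbb R}(s+a+\epsilon)$. This has a pole at $s=1$ exactly when $a\in\mathbb Z_{<0}$ and $y=(-1)^{a+\epsilon}$ acts by $-1$. In both cases the order of the pole is the dimension of the intersection of the summand with $\Sigma$. The factors have no zeros.

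(b) Let $\chi_1,\chi_2$ be characters of $W_{\mathbb R}$ with exponents $a\equiv b\bmod\mathbb Z$ and opposite values of $y$. Then $\gamma(s,\chi_1)\gamma(s,\chi_2)$ is the $\gamma$-factor of the representation induced from $z^a\bar z^b$ [JL, §5]. In a $\gamma$-factor we may therefore replace two-dimensional summands by pairs of characters. We may also exchange the values of $y$ on two characters having the same $y^2$.

Thus a $\gamma$-factor depends only on the eigenvalues of $\lambda$ and of $y$, taken separately, on each eigenspace of $y^2$. It is constant on a component, and $c(w,\phi_{\chi,\nu})=c(w,\phi_{\psi,\nu})$. Finally, $u$ conjugates $\phi_{\psi,\nu}$ to $\phi_{\psi,w\nu}$, so
$$\ell(\nu)/\ell(w\nu)=L(1,\phi_{\psi,\nu},\widehat{\mathfrak u}_w)\big/L(1,\phi_{\psi,\nu},\widehat{\mathfrak u}_w^*).\qquad\square$$

## 3. Projective representations and perverse sheaves

### 3.1. Words

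A *word* is a sequence $\mathbf s=(\chi;s_1,\dots,s_n;\lambda)$. Here $\chi$ is a dominant character with differential $\lambda^+$, the $s_i$ are simple reflections of $H$, and $\lambda\in\lambda^++X^*(T)$ is dominant, possibly singular. Put
$$E(\mathbf s)=\mathcal T\theta_{s_n}\cdots\theta_{s_1}\widehat I(\chi),\qquad \mathcal F(\mathbf s)=p_*\theta_{s_n}\cdots\theta_{s_1}\mathbb C_{O_\chi},$$
$$\mathsf B(\mathbf s)=S\otimes_{S^{s_n}}\cdots\otimes_{S^{s_2}}S\otimes_{S^{s_1}}R_\chi .$$
We say that $\mathbf s$ belongs to the component $\mathcal X$ carrying $\mathcal F(\mathbf s)$. We have $\mathcal F(\mathbf s)=q_*\mathbb C_Y$, where $Y$ is a tower of $\mathbb P^1$-bundles over the closed $K$-orbit $O_\chi$. By (2.1), (W1) and (W3),
$$V(E(\mathbf s))\simeq\mathsf B(\mathbf s)\simeq\mathbb H(\mathcal F(\mathbf s)).\tag{3.1}$$
The ring $R$ acts on $E(\mathbf s)$ through $\widehat I(\chi)$. Let $\mathfrak m$ be its maximal ideal.

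**Lemma 3.1.** *(a) $E(\mathbf s)$ is projective. It has an $R$-stable filtration with quotients $\widehat I(\chi_i)$, where $\chi_i/\chi$ is algebraic and $x_{\chi_i}\in\mathcal X$. The filtration splits after inverting a nonzero element of $R$.*

*(b) If $x_{\chi_1}\in\mathcal X$, then $\widehat I(\chi_1)$ is a quotient of some $E(\mathbf s)$ belonging to $\mathcal X$, and $\lambda^+$ may be prescribed.*

*(c) Every irreducible subrepresentation of $E(\mathbf s)/\mathfrak mE(\mathbf s)$ is large.*

*Proof.* (a) Translation functors have exact adjoints, so they preserve projectives. It remains to treat $\widehat I(\chi)$. After a translation equivalence we may assume that $\operatorname{Re}\lambda^+$ is strictly dominant.

By duality and Frobenius reciprocity, $\operatorname{Hom}(\widehat I(\chi),\pi)$ is dual to the generalized $\chi^{-1}$-eigenspace of the normalized Jacquet module $H_0(\mathfrak n,\pi^\vee)$. If that exponent occurred in $H_1$, a strictly smaller exponent would occur in $H_0$ [HS, Prop. 2.32]. The infinitesimal character excludes this, so the functor is exact.

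The filtration comes from (2.4) with $P=B$. On the two ends of that sequence, $S$ acts by different homomorphisms to $R$. This gives the splitting.

(b) Lift $\chi_1$ to $\mathcal X^+$. If the lift is not dominant, some simple root of its chamber is negative. Then (2.4) exhibits its deformed principal series as a quotient of $\theta_s\widehat I(\chi_2)$, with $\chi_2$ one wall closer to being dominant. Conclude by induction and apply $\mathcal T$.

(c) By (2.4), $I(\chi)$ embeds in $\theta_sI(\chi)$ for every $s$. If $\pi\subset I(\chi)$ is irreducible, adjunction gives $\theta_s\pi\neq0$, so $\pi$ is large. The general case follows by adjunction, because translation does not increase Gelfand–Kirillov dimension. $\square$

### 3.2. Comparison of morphisms

Let $Z_{\mathbf s}=R^{W(K^0)}=H^*(BK^0)$, where $K$ is the group attached to $\chi$. This ring acts on $\mathsf B(\mathbf s)$ through $R$. Call a $C$-linear map $b:\mathsf B(\mathbf s)\to\mathsf B(\mathbf s')$ *homogeneous of type $\gamma$* if $\gamma:Z_{\mathbf s}\to Z_{\mathbf s'}$ is an isomorphism of $H^*(BK)$-algebras and $bz=\gamma(z)b$ for all $z\in Z_{\mathbf s}$.

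**Theorem 3.2.** *If $\mathbf s$ and $\mathbf s'$ belong to different components, then $\operatorname{Hom}(E(\mathbf s),E(\mathbf s'))=0$. If they belong to the same component, the maps*
$$\operatorname{Hom}(E(\mathbf s),E(\mathbf s'))\xrightarrow{\ V\ }\operatorname{Hom}_C(\mathsf B(\mathbf s),\mathsf B(\mathbf s'))\xleftarrow{\ \mathbb H\ }\operatorname{Hom}(\mathcal F(\mathbf s),\mathcal F(\mathbf s'))$$
*are defined and injective. Both have as image the sums of homogeneous maps.*

*Proof.* Write $E,\mathsf B,\mathcal F$ and $E',\mathsf B',\mathcal F'$ for the objects attached to the two words. On spaces of morphisms, $R$ acts through the target.

*First step: generic morphisms.* For generic $\nu$, the Jacquet module of $I(\chi_\nu)$ is the sum of the $w(\chi_\nu)$, $w\in W^\Gamma$. By Frobenius reciprocity, $\operatorname{Hom}(\widehat I(\chi_i),\widehat I(\chi'_j))$ is therefore torsion free, and over $\operatorname{Frac}R$ it has as a basis the standard operators $J(w)$ with $w\chi_i=\chi'_j$. The $R$-torsion in the Jacquet module of $\widehat I(\chi_i)$ contributes nothing, because its support in $\operatorname{Spec}Z(\mathfrak g)$ has dimension less than $\dim\mathfrak a^*$.

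The operator $J(w)$ is $w$-semilinear and generically invertible. So $V(J(w))$ is a nonzero multiple of $w:R\to R$. By (2.2) and Galois theory, these maps form a basis of $\operatorname{Hom}_C(R_{\chi_i},R_{\chi'_j})\otimes\operatorname{Frac}R$.

Lemma 3.1(a) now gives the first assertion of the theorem, the injectivity of $V$, and an isomorphism
$$\operatorname{Hom}(E,E')\otimes\operatorname{Frac}R\simeq\operatorname{Hom}_C(\mathsf B,\mathsf B')\otimes\operatorname{Frac}R.\tag{3.2}$$

*Second step: integrality.* Let $\widetilde G=G\rtimes T_{\rm ad}$, with maximal torus $\widetilde T=T\times T_{\rm ad}$ and centre $\widetilde Z$. Then also $\widetilde T=\widetilde Z\times T_{\rm ad}$. Extend $\chi$ to a character $\tilde\chi$ trivial on $T_{\rm ad}(\mathbb R)$, and extend its deformation in the same way. Extend the finite-dimensional representations defining the translation functors to $\widetilde G$, with $\widetilde Z$ acting by scalars. This extends $E$, and likewise $E'$, to $\widetilde G(\mathbb R)$. In particular $t\in D$ acts on $\operatorname{Hom}(E,E')$ by $f\mapsto f^t=tft^{-1}$.

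As $E$ is projective and $E'$ is $R$-flat, $\operatorname{Hom}(E,E')$ is free over $R$, with reduction $\operatorname{Hom}(E,E'/\mathfrak mE')$. If $f$ is nonzero modulo $\mathfrak m$, its image contains a large representation by Lemma 3.1(c). By (W1) and (W2), some $V(f^t)$ is then nonzero modulo $\mathfrak m$. Evaluating all the $V(f^t)$ on generators of $\mathsf B$ therefore gives a split injection of free $R$-modules. Consequently:

$(*)$ An element $f$ of the left side of (3.2) lies in $\operatorname{Hom}(E,E')$ if and only if $V(f^t)\mathsf B\subset\mathsf B'$ for all $t\in D$.

*Third step: the eigenspaces of $D$.* The quotients in the filtration of $E$ extend to principal series of $\widetilde G(\mathbb R)$. Their characters $\tilde\chi_i$ are algebraic twists of $\tilde\chi$, all with the same restriction to $\widetilde Z(\mathbb R)$.

If $w\chi_i=\chi'_j$, then $\delta=w\tilde\chi_i/\tilde\chi'_j$ is a character of $\widetilde T(\mathbb R)/T(\mathbb R)=T_{\rm ad}(\mathbb R)$. The basis vector $J(w)$ is an eigenvector of $D$, with character $\delta^{-1}|_D$. Moreover $V(J(w))$ is homogeneous, of type $w|_{Z_{\mathbf s}}$. We claim that two basis vectors have the same character of $D$ if and only if they have the same type.

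The restriction of $\delta$ to $\widetilde Z(\mathbb R)$ does not depend on $(w,i,j)$. Hence neither does its restriction to $T_{\rm ad}(\mathbb R)^0$. So two such characters $\delta_1,\delta_2$ agree on $D$ if and only if they are equal. Since they have the same differential, this holds if and only if their elements $y$ are conjugate under the dual torus.

Let $\tilde y$ be attached to $\tilde\chi$. Algebraic twists do not affect $\tilde y$, so the last condition says that $w_1^{-1}w_2$ has a representative centralizing $\tilde y$. The dual of $\widetilde G$ is the semidirect product of $\widehat G_{\rm sc}$ with the dual of $\widetilde Z$, and the latter is a $\Gamma$-stable subtorus of the maximal torus. Thus the centralizer of $\tilde y$ has the same Weyl group as $\widehat G_{\rm sc}^{\,y}$. This group is connected [St, §8], and its Weyl group is $W(K^0)$. Finally, $w_1^{-1}w_2\in W(K^0)$ if and only if $w_1$ and $w_2$ agree on $Z_{\mathbf s}$. This proves the claim.

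The space $\operatorname{Hom}(E,E')$ is the sum of its $D$-eigenspaces. For an eigenvector, $(*)$ reduces to $V(f)\mathsf B\subset\mathsf B'$. So the image of $V$ is as asserted.

*Fourth step: sheaves.* Put $K'=K^0\widehat T^\Gamma$. This group is normal in $K$ and contains the stabilizers of the points of $O_\chi$ and $O_{\chi'}$. We have $H^*(BK')=H^*(BK^0)$, and $K/K'$ is the Galois group of this ring over $H^*(BK)$.

The complexes $\mathcal F,\mathcal F'$ are induced from $K'$-equivariant complexes $\mathcal F_0,\mathcal F'_0$, built in the same way from connected closed orbits. By Mackey's formula,
$$\operatorname{Hom}_K(\mathcal F,\mathcal F')=\bigoplus_{\gamma\in K/K'}\operatorname{Hom}_{K'}(\gamma_*\mathcal F_0,\mathcal F'_0),$$
and the summands act on cohomology by maps of the different types. It suffices to prove that $H^*_{K'}$ identifies $\operatorname{Hom}_{K'}(\mathcal G,\mathcal F_0')$ with the $H_{K'}^*(X)$-linear maps, whenever $\mathcal G=q_*\mathbb C_Y$ with $Y$ smooth, projective and without odd cohomology.

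This class of $\mathcal G$ is stable under $p^*$ and $\theta_s$. By (2.1), the adjunctions of $p_*$ and $\theta_s$ become the usual adjunctions of restriction and extension of scalars. We may therefore assume that $X$ is the full flag variety, and that $\mathcal F'_0$ is the constant sheaf on the $K'$-orbit of $x=x_{\chi'}$.

A cocharacter of $\widehat A$ contracts an open neighbourhood $\Omega$ of $x$ to $x$. Hence $H^*(q^{-1}\Omega)=H^*(q^{-1}x)$ is pure, and $H^*(Y)$ surjects onto it. It follows that $H^*(q^{-1}x)$ is even, that $\mathsf N=H^*_{\widehat T^\Gamma}(q^{-1}x)$ is free over $R$, and that $\mathsf N$ is a quotient of
$$H^*_{\widehat T^\Gamma}(Y)=R\otimes_{H^*(BK')}H^*_{K'}(Y).$$
Since $S\to R$ is surjective, $H^*_{K'}(Y)\to\mathsf N$ is already surjective. By localization, its kernel is generically supported at the other orbits of fixed points. So every linear map from $H^*_{K'}(Y)$ to $R_{\chi'}$ factors through $\mathsf N$. These maps form $\operatorname{Hom}_R(\mathsf N,R)$, which is $\operatorname{Hom}_{K'}(\mathcal G,\mathcal F'_0)$ by adjunction. $\square$

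### 3.3. The equivalence and its rigidity

Let $\mathcal P(\mathcal X)$ be the category of summands of finite sums of the $E(\mathbf s)$ belonging to $\mathcal X$. By Lemma 3.1(b) and Casselman's theorem, the projective cover of each irreducible representation lies in some $\mathcal P(\mathcal X)$. By Theorem 3.2 this component is unique.

Define $\mathcal S(\mathcal X)$ in the same way from the $\mathcal F(\mathbf s)$, allowing even shifts. By the decomposition theorem, its indecomposable objects are shifts of simple perverse sheaves. Its morphisms are of even degree, because $\mathbb H$ is faithful and takes even values.

Theorem 3.2 gives an equivalence
$$\Psi:\mathcal P(\mathcal X)\to\mathcal S(\mathcal X),\qquad\text{with}\quad \mathbb H\circ\Psi=V .$$
By construction it carries $\theta_s$ to $\theta_s$ and $\mathcal T$ to $p_*$. By adjunction it carries $\mathcal T^*$ to $p^*$.

The endomorphism algebras are finite over $C$, so quotients of objects of $\mathcal P(\mathcal X)$ are finitely presented. A morphism of right exact functors defined on $\mathcal P(\mathcal X)$ therefore extends to these quotients.

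If $s_1\cdots s_n$ is the longest element, then $q$ is surjective and the constant sheaf is a summand of $\mathcal F(\mathbf s)$. Let $E_0=\Psi^{-1}(\mathbb C)$. It represents $V$, and $\operatorname{End}E_0=C$ is local. So $E_0$ is the projective cover of the unique $\eta$-generic irreducible representation attached to $\mathcal X$.

**Remark 3.3.** The equivalence does not depend on choices. By Yoneda's lemma, a natural automorphism of $V$ is a unit of $C$. Likewise, an $S$-linear natural automorphism of $S\otimes_{S^s}V$ is a unit of $S\otimes_{S^s}C$. So a change of the natural isomorphisms used in (3.1) multiplies (3.1) by a unit of the commutative ring $\mathsf B(\mathbf s)$. This is a homogeneous automorphism, and it comes from a unique automorphism of $\mathcal F(\mathbf s)$.

In particular, let $a$ be an automorphism of the pinned group $G$ over $\mathbb R$. Let $u$ be the corresponding automorphism of ${}^LG$, composed with conjugation by any element of $\widehat G$. Transport of structure permutes the words. It gives a natural isomorphism
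$$\Psi(aE)\simeq u_*\Psi(E)\tag{3.3}$$
inducing the identity of $V(aE)=V(E)$. Since $\mathbb H$ is faithful, this property characterizes (3.3). These isomorphisms are therefore compatible with composition.

## 4. Parabolic induction and hyperbolic localization

### 4.1. The functor Res

Let $\mathcal X_M$ be a component for $M$, and $\mathcal X$ the component for $G$ containing it. Objects attached to $\mathcal X_M$ carry the index $M$. Then $K_M=K\cap\widehat M$, and $X_M$ is a connected component of the fixed locus of $\widehat A_M$ in $X$. Write $i:X_M\to X$ for the inclusion.

Choose a cocharacter of $\widehat A_M$ contracting $\widehat U^-$. The attracting set of $X_M$ is $X^-=(\widehat U^-\cap H)X_M$. With $j:X^-\to X$ the inclusion, put
$$\operatorname{Res}\mathcal F=(j^!\mathcal F)|_{X_M}.$$
This is also the direct image of $j^!\mathcal F$ under the retraction onto $X_M$. There is a natural map $\iota:\operatorname{Res}\mathcal F\to i^*\mathcal F$.

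Let $e\in C_M$ be the Euler class of the normal bundle of $X^-$, restricted to $X_M$. Then $\operatorname{Res}\mathbb C$ is an even shift of $\mathbb C$, and on it $\iota$ is multiplication by $e$.

**Lemma 4.1.** *(a) $\operatorname{Res}$ maps $\mathcal S(\mathcal X)$ to $\mathcal S(\mathcal X_M)$. The complexes $\operatorname{Res}\mathcal F$ and $i^*\mathcal F$ have the same class in the Grothendieck group.*

*(b) The map $\iota$ becomes an isomorphism when $e$ is inverted.*

*Proof.* For (b), work in an open set in which $X^-$ is closed, and let $v$ be the inclusion of its complement. The cone of $\iota$ is $i^*v_*v^*\mathcal F$. The cohomology class of $X^-$ vanishes on the complement and restricts to $e$ on $X_M$. So $e$ kills the cone.

The image of $e$ in $R_M$ is nonzero. Hence each stalk of the cone has torsion $\widehat A_M$-equivariant cohomology. As $\widehat A_M$ is central in $K_M$, each isotypic part of the stalk under the component group of the stabilizer has Euler characteristic zero. This proves the second assertion of (a).

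For the first assertion, let $\mathcal F=q_*\mathbb C_Y$ come from a word. The Białynicki-Birula decomposition of $Y$ filters $\operatorname{Res}\mathcal F$ by even shifts of complexes $q_*\mathbb C_{Y'}$. Here $Y'$ is a $K_M$-orbit of components of $Y^{\widehat A_M}$ lying over $X_M$.

The fixed locus in $O_\chi$ is a union of closed $K_M$-orbits. Each contains a point $x_{w\chi}$ with $w\in W^\Gamma$, and $w\chi$ is $W_M^\Gamma$-conjugate to a character dominant for $M$. At each stage of the tower $Y$, the fibre over a fixed point is either fixed pointwise or has two fixed points. The first case gives a functor $\theta_s$ for $M$. The second gives the identity and a translation equivalence. So $q_*\mathbb C_{Y'}$ comes from a word for $M$. The filtration splits, because there are no morphisms of odd degree. $\square$

### 4.2. The adjunction

**Theorem 4.2.** *Let $E\in\mathcal P(\mathcal X)$ and $E'\in\mathcal P(\mathcal X_M)$, and put $\mathcal F=\Psi E$, $\mathcal G=\Psi E'$. There is a natural isomorphism*
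$$\operatorname{Hom}(E,I_PE')\simeq\operatorname{Hom}(\operatorname{Res}\mathcal F,\mathcal G),\qquad f\mapsto g,$$
*characterized by the equality of maps $\mathbb H(\mathcal F)\to\mathbb H(\mathcal G)$*
$$V(f)=\mathbb H(e\,g\,\iota^{-1})\circ i^*.\tag{4.1}$$
*Here $V(I_PE')$ is identified with $V(E')$ by the Jacquet integral.*

*Proof.* For $v\in\mathbb H(\mathcal F)=\operatorname{Hom}(\mathbb C,\mathcal F)$ we have $\iota\circ\operatorname{Res}(v)=e\,i^*v$. So (4.1) says that $V(f)(v)=g\circ\operatorname{Res}(v)$.

The map $V(f)$ determines $f$, by the first step of the proof of Theorem 3.2. The right side of (4.1) determines $g$. Indeed, by localization at the $\widehat A$-fixed points, the image of $i^*$ generates $\mathbb H(i^*\mathcal F)$ generically, and $\mathbb H(\mathcal G)$ is torsion free. Uniqueness and naturality follow, and existence need only be checked on a family of $E'$ whose summands generate $\mathcal P(\mathcal X_M)$.

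It is enough to construct *any* isomorphism natural in $E$ and $E'$. For $E=E_0$, such an isomorphism is an automorphism of the functor $V$ on $\mathcal P(\mathcal X_M)$, hence a unit of $C_M$. After dividing by that unit, naturality with respect to $v:E_0\to E$ gives (4.1).

Let $\lambda_1$ be the infinitesimal character of $\mathcal X_M$.

*First step: $\lambda_1$ is regular for $G$ and positive on the integral coroots of $U$.* Then $X^-$ is open, so $\operatorname{Res}=i^*$. A word $\mathbf s$ for $M$ with $\lambda^+=\lambda=\lambda_1$ is also a word for $G$, and $I_PE^M(\mathbf s)\simeq E^G(\mathbf s)$ by §2.3.

The two towers are related by $Y=K\times_{K\cap\widehat P}Y_M$. Hence the right adjoint $i_*$ of $i^*$ sends $\mathcal F^M(\mathbf s)$ to $\mathcal F^G(\mathbf s)$, and $\mathbb H\circ i_*=\mathbb H$. By Remark 3.3, there is an isomorphism $\Psi I_PE^M(\mathbf s)\simeq i_*\Psi E^M(\mathbf s)$ inducing the identity of $V(E^M(\mathbf s))$. It is natural because $\mathbb H$ is faithful. Adjunction gives the result.

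*Second step: $\lambda_1$ is regular for $G$.* We argue by induction on the number of integral coroots of $U$ on which it is negative. If this number is not zero, some simple root of its chamber lies in $U^-$. So it suffices to pass from $\lambda_1$ to $s_\alpha\lambda_1$ in the situation of (2.4).

Let $\operatorname{Res}'$ be the functor for $s_\alpha\lambda_1$. The two fixed components map isomorphically onto the same variety under $p_s$. Their attracting sets together form the inverse image of one attracting set, and the one for $\lambda_1$ is open in it. This gives a natural triangle
$$\operatorname{Res}'\mathcal F\to\operatorname{Res}\theta_s\mathcal F\to\operatorname{Res}\mathcal F\to .$$
Its connecting map has odd degree, so it vanishes. We obtain two exact sequences, the second from (2.4):
$$0\to\operatorname{Hom}(\operatorname{Res}\mathcal F,\mathcal G)\to\operatorname{Hom}(\operatorname{Res}\theta_s\mathcal F,\mathcal G)\to\operatorname{Hom}(\operatorname{Res}'\mathcal F,\mathcal G)\to0,$$
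$$0\to\operatorname{Hom}(E,I_PE')\to\operatorname{Hom}(\theta_sE,I_PE')\to\operatorname{Hom}(E,I_PE'')\to0 .$$

The middle terms are naturally isomorphic by the induction hypothesis. Let $z\in S$ be a nonzero linear form with $sz=-z$. It acts on these sequences in two ways, through $E$ or $\mathcal F$, and through $E'$ or $\mathcal G$. The two actions agree on the left terms. On the right terms they are opposite and injective, since no root vanishes on $\mathfrak a^*$. So in both sequences the left term is the kernel of the difference of the two actions. The isomorphism therefore passes to the quotients.

*Third step: the general case.* Choose a regular component $\mathcal X^+\to\mathcal X$, and a fixed component $X_M^+\subset X^+$ lying over $X_M$. The map between the attracting sets is smooth, so $\operatorname{Res}\,p^*\simeq p^*\operatorname{Res}$ up to an even shift. For $E^+\in\mathcal P(\mathcal X_M^+)$, the second step gives
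$$\operatorname{Hom}(E,I_P\mathcal TE^+)=\operatorname{Hom}(\mathcal T^*E,I_PE^+)\simeq\operatorname{Hom}(\operatorname{Res}p^*\mathcal F,\Psi E^+)=\operatorname{Hom}(\operatorname{Res}\mathcal F,p_*\Psi E^+).$$
This is natural in $E$ and $E^+$. After correction by a unit of the ring $C_M^+$ attached to $\mathcal X_M^+$, it satisfies (4.1). The summands of the $\mathcal TE^+$ generate $\mathcal P(\mathcal X_M)$ by Lemma 3.1(b). $\square$

Put $rE=\Psi^{-1}\operatorname{Res}\Psi E$. By exactness, the theorem extends to every quotient $\tau$ of an object of $\mathcal P(\mathcal X_M)$:
$$\operatorname{Hom}(E,I_P\tau)=\operatorname{Hom}(rE,\tau).\tag{4.2}$$

### 4.3. Stalks and microlocal stalks

Let $\phi$ be a parameter of $M$, let $x=x_\phi$, and let $O$ be its $K$-orbit. For a subquotient of $\widehat{\mathfrak g}$ under $\widehat A_M$, the superscripts $+,0,-$ denote the parts with weights in $\widehat{\mathfrak u},\widehat{\mathfrak m},\widehat{\mathfrak u}^-$. Thus $\Sigma^0$ is the slice for $M$. Let $e_O$ and $e_\Sigma$ be the products of the weights of $(T_xO)^+$ and $\Sigma^+$. The image of $e$ in $R_M$ is $e_Oe_\Sigma$.

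For an Arthur parameter $\psi$ of $M$, let $\widehat\mu_G$ and $\widehat\mu_M$ be the $\widehat A_M$-equivariant versions of $\mu_\psi$ for $G$ and $M$. On semisimple complexes they are free $R_M$-modules with reduction $\mu_\psi$, since $\mu_\psi$ of a perverse sheaf lies in one degree. Restriction to $\Sigma^0$ is an $N_\psi$-equivariant map $i^*:\widehat\mu_G(\mathcal F)\to\widehat\mu_M(i^*\mathcal F)$.

**Lemma 4.3.** *(a) If $\Sigma^+=0$, then $(\operatorname{Res}\mathcal F)_x$ is naturally an even shift of $\mathcal F_x$, compatibly with the centralizer of $\phi$ in $\widehat M$.*

*(b) If $\phi=\phi_\psi$ for an Arthur parameter $\psi$ of $M$, there is a natural isomorphism $h:\widehat\mu_M(\operatorname{Res}\mathcal F)\to\widehat\mu_G(\mathcal F)$ such that $\iota=e_O\cdot i^*\circ h$.*

*Proof.* Choose a complement $\mathfrak s\simeq T_xO$ to the stabilizer of $x$ in $\mathfrak k$, stable under the centralizer of $\phi$ in $\widehat M$. The map $(v,z)\mapsto\exp(v)z$ from $\mathfrak s\times\Sigma$ to $X$ is equivariant and is a local analytic isomorphism at the origin. It pulls $\mathcal F$ back to $\mathbb C\boxtimes\mathcal F|_\Sigma$, and it identifies $X^-$ locally with $\mathfrak s^{\le0}\times\Sigma^{\le0}$.

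So on $\Sigma^0$, near $x$, $\operatorname{Res}\mathcal F$ is an even shift of the hyperbolic localization of $\mathcal F|_\Sigma$. The map $\iota$ is $e_O$ times the corresponding map for $\Sigma$. This proves (a).

For (b), work on $\Sigma$, and let $j:\Sigma^{\le0}\to\Sigma$ be the inclusion. Consider
$$\widehat\mu_G(\mathcal F)\longleftarrow\widehat\mu_G(j_*j^!\mathcal F)\longrightarrow\widehat\mu_M\big((j^!\mathcal F)|_{\Sigma^0}\big).$$
The two composites to $\widehat\mu_M(i^*\mathcal F)$ agree, so it suffices to show that both arrows are isomorphisms. The form $\xi$ is $\widehat A_M$-invariant, and our cocharacter contracts $\Sigma^{\le0}$ to $\Sigma^0$. This settles the right arrow.

For the left arrow, put $\Omega=\Sigma\setminus\Sigma^{\le0}$. We must show that $H^*(\Omega,\Omega\cap\xi^{-1}(1);\mathcal F)=0$. The cocharacter acts on $\Omega$ with finite stabilizers, and $\Omega/\mathbb G_m$ is proper over the affine quotient $\Sigma/\!/\mathbb G_m$. Both $\xi$ and $\mathcal F$ descend to the quotient stack. There are no vanishing cycles on it, since $\xi$ has no stratified critical point in $\Omega$.

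By properness, the direct image on the cone $\Sigma/\!/\mathbb G_m$ has no vanishing cycles at the vertex. This says that the $\mathbb G_m$-equivariant relative cohomology vanishes. The Gysin sequence gives the ordinary vanishing, and the $\widehat A_M$-equivariant vanishing follows. $\square$

## 5. The representation $\pi^A(\psi)$

### 5.1. Identification of the parameters

**Proposition 5.1.** *If $E$ is the projective cover of an irreducible representation $\pi$, then $\Psi E$ is a shift of $\mathrm{IC}(\pi)$.*

*Proof.* By §2.2, it suffices to prove
$$\dim\operatorname{Hom}(E,\pi)=\langle\pi,\Psi E\rangle\tag{5.1}$$
for all $E$ and all virtual representations $\pi$. We argue by induction on the dimension of $G$. Call $\pi$ *good* if (5.1) holds for all $E$. By (2.3) and §3.3, the functors $\theta_s$ and $\mathcal T$ preserve good representations. Since $\mathcal T$ is surjective on Grothendieck groups, we may assume that the infinitesimal character is regular.

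A properly induced representation is good. Indeed, by (4.2), the induction hypothesis, Lemma 4.1(a) and (2.3),
$$\dim\operatorname{Hom}(E,I_P\tau)=\langle\tau,\operatorname{Res}\Psi E\rangle=\langle\tau,i^*\Psi E\rangle=\langle I_P\tau,\Psi E\rangle .$$

Let $\delta$ be an $\eta$-generic relative discrete series. Its projective cover is $E_0\in\mathcal P(\mathcal X)$ for some $\mathcal X$. It is a constituent of some $I(\chi)$ with $x_\chi\in\mathcal X$, so by (2.3) its parameter lies in $\mathcal X$. Thus $\mathrm{IC}(\delta)$ is a shift of the constant sheaf $\Psi E_0$, and $\delta$ is good.

By the Hecht–Schmid identities [V2, Ch. 8], coherent continuation permutes the members of a discrete Langlands packet transitively, up to signs and properly induced representations. Each such packet has an $\eta$-generic member. So all relative discrete series are good. Together with the properly induced representations they span the Grothendieck group. $\square$

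### 5.2. The canonical model

The functor $\mu_\psi$ kills all morphisms of positive degree between simple perverse sheaves. Hence there is a semisimple representation $\pi^A(\psi,G)$, unique up to unique isomorphism, with
$$\operatorname{Hom}(E,\pi^A(\psi,G))=\mu_\psi(\Psi E)^*\tag{5.2}$$
naturally in $E$. The group $A(\psi)$ acts on it.

More generally, let $(a,u)$ be as in (3.3), and suppose that $u\circ\psi=\psi$. Then $u$ preserves $\Sigma$ and $\xi$. The resulting maps
$$\operatorname{Hom}(aE,a\pi^A)=\mu_\psi(\Psi E)^*\xrightarrow{\ u\ }\mu_\psi(u_*\Psi E)^*=\operatorname{Hom}(aE,\pi^A)$$
define an isomorphism $\pi^A(u):a\pi^A(\psi,G)\to\pi^A(\psi,G)$.

Let $\pi_\psi$ correspond to the trivial local system on the orbit of $\phi_\psi$. It occurs once in the packet.

**Theorem 5.2.** *As a representation of $G(\mathbb R)\times A(\psi)$, we have $\pi^A(\psi,G)\simeq\bigoplus\pi\boxtimes\rho_\pi$. The $\pi^A(u)$ are multiplicative and extend the action of $S_\psi$. On $\pi_\psi$, the map $\pi^A(u)$ is induced by the isomorphism of standard modules which preserves a Whittaker functional.*

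Applied to $M$, with $a=\operatorname{Ad}(\tilde w_u)$, this is Theorem 1.1.

*Proof.* The first assertion follows from Proposition 5.1 and the self-duality of $\rho_\pi$. The second follows from Remark 3.3.

For the third, put $\phi=\phi_\psi$ and $x=x_\phi$, and let $S_\phi$ be the centralizer of $\phi$. Define a representation $\Delta$ by
$$\operatorname{Hom}(E,\Delta)=\big(H^*((\Psi E)_x)^*\big)^{S_\phi}.$$
As above, $u$ defines an isomorphism $a\Delta\to\Delta$. Taking $E=E_0$ shows that $V(\Delta)$ is a line on which $u$ acts trivially.

The natural map $\mu_\psi(\mathcal F)\to H^*(\mathcal F_x)$ is an isomorphism for $\mathcal F=\mathrm{IC}(\pi_\psi)$. It gives a $u$-equivariant map $\Delta\to\pi^A(\psi,G)$ whose image contains $\pi_\psi$. It remains to see that $\Delta$ is the standard module of $\pi_\psi$.

After conjugation, $\phi$ is a strictly dominant twist of a tempered parameter of a standard Levi subgroup $M_1$. Then $S_\phi\subset\widehat M_1$. The eigenvalues of $\lambda+\lambda'$ on $\widehat{\mathfrak m}_1+\widehat{\mathfrak u}_1$ have nonnegative real part, so $\Sigma^0=\Sigma^+=0$ for this Levi subgroup. By Lemma 4.3(a) and (4.2), $\Delta=I_{P_1}(\Delta_1)$, where $\Delta_1$ is defined in the same way for $M_1$. Since $\Sigma^0=0$, the orbit of $x$ for $M_1$ is open. Hence $\Delta_1$ is the generic irreducible member of the Langlands packet of $\phi$ for $M_1$, as required. $\square$

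## 6. The intertwining relation

Let $\psi$ be an Arthur parameter of $M$, and let $\mathcal X_M\subset\mathcal X$ be the components of $\phi_\psi$. Put $\tau=\pi^A(\psi,M)$, and let $\widehat\tau=\tau\otimes R_M$ be the formal family $\tau_\nu$. For an $R_M$-module, ${}^\vee$ denotes the $R_M$-dual.

**Lemma 6.1.** *There is a natural isomorphism $\operatorname{Hom}(E',\widehat\tau)\simeq\widehat\mu_M(\Psi E')^\vee$ on $\mathcal P(\mathcal X_M)$ which reduces to (5.2) at $\nu=0$.*

*Proof.* Write $M(\mathbb R)=M^1\times A_M(\mathbb R)^0$, and split $\mathfrak t^*$ accordingly. For a word $\mathbf s$ for $M$, we then have $E(\mathbf s)=E^1(\mathbf s)\widehat\otimes R_M$ and $\mathsf B(\mathbf s)=\mathsf B^1(\mathbf s)\widehat\otimes R_M$. The complex $\mathcal F(\mathbf s)$ is equivariant for $\widehat M/\widehat A_M$, and its cohomology for that group is $\mathsf B^1(\mathbf s)$. Choose the isomorphisms (3.1) so that they respect these factors.

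In both categories, the spaces of morphisms have the form $\operatorname{Hom}^1\widehat\otimes R_M$, where $\operatorname{Hom}^1$ consists of the morphisms sending $\mathsf B^1(\mathbf s)$ into $\mathsf B^1(\mathbf s')$. Both functors in the lemma are obtained from (5.2), restricted to $\operatorname{Hom}^1$, by extension of scalars to $R_M$. $\square$

By this lemma and the construction of §5.2, each $u\in N_\psi$ defines an isomorphism $\widehat\pi^A(u):w_u\widehat\tau\to\widehat\tau$. It covers $\nu\mapsto w_u\nu$ and reduces to $\pi^A(u)$ at $\nu=0$.

**Theorem 6.2.** *For $u\in N_\psi$, the operator $R_P(w_u,\tau_\nu,\psi_\nu)$ is regular at $\nu=0$. There is an isomorphism $I_P(\tau)\simeq\pi^A(\psi,G)$, independent of $u$, which carries $R(u)$ to the action of $u$.*

*Proof.* Put $w=w_u$. The element $u$ centralizes $y$ and $\lambda$. Since the centralizer of $\lambda$ is connected, $u$ lies in $K$. It normalizes $K_M$ and preserves $X_M$.

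Let $e_0\in C_M$ be the Euler class of the normal bundle of $X_M$ in $X$. It is fixed by $u$, it is a multiple of $e$, and its image in $R_M$ is nonzero. Throughout, $E\in\mathcal P(\mathcal X)$ and $\mathcal F=\Psi E$.

*First step: an operator defined by the geometry.* By Theorem 4.2 and Lemma 4.1(b), the formula $\beta(f)=e\,g\,\iota^{-1}$ defines a natural isomorphism
$$\beta:\operatorname{Hom}(E,I_PE')[e_0^{-1}]\simeq\operatorname{Hom}(i^*\mathcal F,\Psi E')[e_0^{-1}],$$
and $V(f)=\mathbb H(\beta f)\circ i^*$.

The $K$-equivariance of $\mathcal F$ gives an isomorphism $u_*i^*\mathcal F\simeq i^*\mathcal F$, which fixes the classes coming from $\mathbb H(\mathcal F)$. Together with (3.3), it turns transport by $u$ into an isomorphism
$$\mathcal J:\operatorname{Hom}(E,I_PE')[e_0^{-1}]\to\operatorname{Hom}(E,I_P(wE'))[e_0^{-1}],\qquad V(\mathcal Jf)=V(f).$$
It is natural in $E$ and $E'$. By exactness it extends, with the same property, to quotients of objects of $\mathcal P(\mathcal X_M)$.

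*Second step: identification of $\mathcal J$.* Apply this to $\widehat I^M(\chi)$, with $x_\chi\in\mathcal X_M$. By naturality in $E$, a multiple of $\mathcal J$ by a power of $e_0$ is composition with a morphism $\widehat I(\chi)\to\widehat I(w\chi)$. Such a morphism is determined by its effect on $V$, by the first step of the proof of Theorem 3.2. By (2.5), $\mathcal J$ is therefore the operator $c(w,\phi_{\chi,\nu})J_P(w)$, for $\nu$ in the formal neighbourhood of $0$ in $\mathfrak a^*$.

Both operators can be restricted to $\mathfrak a_M^*$, and both are functorial in the inducing representation. Each irreducible summand of $\tau$ is a quotient of such an $I^M(\chi)$. Lemma 2.1(b) now gives, on $I_P(\widehat\tau)$,
$$R_P(w,\tau_\nu,\psi_\nu)=\frac{\ell(\nu)}{\ell(w\nu)}\,\mathcal J.\tag{6.1}$$

*Third step: comparison of lattices.* By (4.2) and Lemma 6.1,
$$\operatorname{Hom}(E,I_P\widehat\tau)=\widehat\mu_M(\operatorname{Res}\mathcal F)^\vee .$$
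If $f$ corresponds to $g$, then $\beta(f)=e\,g\,\iota^{-1}$ is a linear form on $\widehat\mu_M(i^*\mathcal F)[e_0^{-1}]$. Both $\mathcal J$ and $\widehat\pi^A(u)$ were defined by transport by $u$. Hence $\beta$ carries $I_P(\widehat\pi^A(u))\circ\mathcal J$ to the action of $u$ on these linear forms.

Define a linear form on $\widehat\mu_G(\mathcal F)$, with values in $\operatorname{Frac}R_M$, by
$$\Theta(f)=\ell\cdot\beta(f)\circ i^* .$$
The map $i^*$ is $u$-equivariant. So by (6.1), $\Theta$ carries
$$I_P(\widehat\pi^A(u))\circ R_P(w,\tau_\nu,\psi_\nu)$$
to the action of $u$.

On the other hand, Lemma 4.3(b) gives $\iota^{-1}\circ i^*=e_O^{-1}h^{-1}$, and $e$ acts by $e_Oe_\Sigma$. Therefore
$$\Theta(f)=(\ell\,e_\Sigma)\cdot g\circ h^{-1}.$$
The factor $\ell\,e_\Sigma$ is a unit by Lemma 2.1(a). So $\Theta$ is an isomorphism of $R_M$-modules
$$\operatorname{Hom}(E,I_P\widehat\tau)\simeq\widehat\mu_G(\mathcal F)^\vee,$$
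with no denominators. It is natural in $E$ and independent of $u$.

The right side is stable under $u$. Taking $E$ to be a projective generator, we see that the normalized operator is regular at $\nu=0$. Reduction at $\nu=0$ gives a natural isomorphism
$$\operatorname{Hom}(E,I_P\tau)\simeq\mu_\psi(\Psi E)^*=\operatorname{Hom}(E,\pi^A(\psi,G)),$$
which carries $R(u)$ to the action of $u$. By Yoneda's lemma it comes from the required isomorphism of representations. $\square$

*Proof of Corollary 1.3.* Assertion 1 follows by taking traces.

If $u\in S_\psi^0$, then $R(u)=1$. For $\tau_1\in\Pi(\psi,M)$, the operator $R(u)$ maps $I_P(\tau_1)\otimes\rho_{\tau_1}$ to the summand indexed by $w_u\tau_1$. So $w_u\tau_1\simeq\tau_1$. On this summand, $R(u)$ is the tensor product of the normalized operator on $I_P(\tau_1)$ and an operator on $\rho_{\tau_1}$. As the product is the identity, both factors are scalar. This is assertion 2.

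Under the hypothesis of assertion 3, $\widehat A_M$ is a maximal torus of $S_\psi^0$. Its normalizer then meets every component of $S_\psi$. $\square$
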